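\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\newtheorem{maincorollary}[main]{Corollary}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\gS}{\mathsf{S}}
\newcommand{\gA}{\mathsf{A}}
\newcommand{\gC}{\mathsf{C}}
\newcommand{\gF}{\mathsf{F}}
\newcommand{\gK}{\mathsf{K}}
\newcommand{\SO}{\mathsf{SO}}

\title[Finite isotropy groups and positive curvature]{Finite isotropy groups of torus actions and rigidity in positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

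\begin{document}

\begin{abstract}
We show that a closed, orientable, positively curved manifold is a rational cohomology sphere or projective space if it carries an isometric torus action whose rank is large compared with the $p$-rank of its finite isotropy groups, for some prime $p$. Nothing is assumed about the dimension or the topology. For even-dimensional manifolds without odd rational cohomology, any action of rank five suffices, and this is optimal. We also prove Hopf's conjecture on the Euler characteristic for actions of rank two, with the exception of one pattern of weights.
\end{abstract}
\maketitle

A central question in the Grove symmetry program is how much torus symmetry forces a positively curved manifold to resemble a rank one symmetric space. For a long time all answers needed a torus whose rank grows with the dimension, as in Wilking's work \cite{Wil}. Kennard, Wiemeler, and Wilking \cite{KWW1} found the first bounds that do not depend on the dimension. Call a closed manifold \emph{standard} if it has the rational cohomology ring of a sphere, a complex projective space, or a quaternionic projective space. They proved that the fixed-point components of an isometric $\gT^5$-action on a closed, orientable, positively curved manifold are standard.

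One would like to conclude that the manifold itself is standard once the rank exceeds a universal constant. This is known under two kinds of hypotheses. The first is the vanishing of odd Betti numbers \cite{KWW1,Nie}. The second is that all isotropy groups near a fixed point have an odd number of components, in which case rank nine is enough \cite{KWW2}. That result rests on Seymour's classification of regular matroids, and a single isotropy group of order two puts an action out of its reach.

Our first theorem replaces the second hypothesis by an arbitrary bound at an arbitrary prime. Manifolds are connected throughout.

\begin{main}\label{thm:A}
Let $p$ be a prime, let $r\ge 0$, and let $d\ge p^{9(p+1)(r+1)}$. Suppose $\gT^d$ acts effectively and isometrically on a closed, orientable, positively curved manifold $M^n$, and that no finite isotropy group contains $\Z_p^{r+1}$. Then $M$ has the rational cohomology of $\s^n$, $\CP^{\frac n2}$, or $\HP^{\frac n4}$.
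\end{main}

The theorem holds in even and odd dimensions, and the hypothesis is needed only near one orbit of dimension at most one. It does not bound the orders of the isotropy groups. For instance, one universal rank works for all actions whose finite isotropy groups are cyclic ($p=2$, $r=1$), and one works for all actions whose finite isotropy groups are $2$-groups ($p=3$, $r=0$). Read in the other direction, a non-standard example with $\gT^d$-symmetry must have, for each prime $p$, finite isotropy groups whose $p$-rank grows at least like $\log d$. We have not tried to optimize the bound on $d$.

Under the first kind of hypothesis we find the exact threshold in even dimensions.

\begin{main}\label{thm:B}
Let $M^n$ be a closed, orientable, positively curved manifold of even dimension with vanishing odd Betti numbers. If $\gT^5$ acts effectively and isometrically on $M$, then $M$ has the rational cohomology of $\s^n$, $\CP^{\frac n2}$, or $\HP^{\frac n4}$.
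\end{main}

The rank was seven in \cite{KWW1} and six in \cite{Nie}. It cannot be lowered to four, since $\mathsf F_4$ acts on the Cayley plane and on the Wallach flag manifold $W^{24}=\mathsf F_4/\mathsf{Spin}(8)$ \cite{Wal}. The proof builds on recent work of Nienhaus and Wulle \cite{NW}, who showed that fixed-point components of $\gT^3$-actions are either standard or rationally $\s^2\times\HP^m$. They ask whether the second case occurs. What we add is that it does not occur in the setting of Theorem~\ref{thm:B}.

The same paper proves Hopf's conjecture, that an even-dimensional positively curved manifold has positive Euler characteristic, in the presence of $\gT^3$-symmetry. A counterexample without continuous symmetry has been announced in \cite{GFL}. In rank two, fixed-point components need not be standard, because a two-torus in $\mathsf G_2$ acts on $W^{24}$ with fixed-point set $W^6$. The normal weights of this action are $\alpha$, $\beta$, and $\alpha+\beta$, each with multiplicity three. We say that a representation of $\gT^2$ has \emph{Wallach type} if it has weights $\alpha$, $\beta$, and $\alpha+\beta$, with $\alpha,\beta$ linearly independent, such that every non-zero weight has an integer multiple among these three. We call the three weights its \emph{roots}. The next result says that this pattern is the only obstacle in rank two.

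\begin{main}\label{thm:C}
Let $F$ be a fixed-point component of an effective, isometric $\gT^2$-action on a closed, orientable, positively curved manifold. Unless the isotropy representation at $F$ has Wallach type, $F$ is standard or has the rational cohomology of $\s^2\times\HP^m$.
\end{main}

\begin{maincorollary}\label{cor:D}
Let $\gT^2$ act effectively and isometrically on a closed, positively curved manifold $M$ of even dimension. Then $\chi(M)>0$, unless there is a fixed-point component of dimension at least six whose isotropy representation has Wallach type, with every root of multiplicity at least three.
\end{maincorollary}

These results stop short of the two problems behind them. We do not know whether the hypothesis on isotropy groups in Theorem~\ref{thm:A} can be dropped, nor whether the exception in Corollary~\ref{cor:D} is necessary.

Theorems~\ref{thm:A} and~\ref{thm:C} come from two statements about representations. The $\gS^1$-splitting theorem of \cite{KWW1} requires rank at least three. The first statement identifies the representations of rank two that fail to split.

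\begin{main}[Splitting in rank two]\label{thm:E}
A faithful representation $\gT^2\to\SO(V)$ has Wallach type, or else there is a finite subgroup $\gF$ such that $\gT^2/\gF$ acts faithfully on $V^{\gF}$ with weights lying on exactly two lines.
\end{main}

The second finds fixed-point sets of small codimension.

\begin{main}\label{thm:F}
Let $\gT^d\to\SO(V)$ be a faithful representation in which no finite isotropy group contains $\Z_p^{r+1}$, and assume $d\ge\ell:=p^{8(p+1)(r+1)}$. Then there are subgroups $\gA_0\subseteq\gA_1\subseteq\dots\subseteq\gA_{d-\ell}$ of $\gT^d$ with $\gA_j\cong\Z_p^j$ and
\[
\dim V^{\gA_{j+1}}\ge\tfrac34\dim V^{\gA_j}.
\]
Moreover, the kernel of the action on $V^{\gA_j}$ has dimension at least $j-r$.
\end{main}

Its proof uses no structure theory of matroids. If the subgroups do not exist, a sampling argument due to Dudley \cite{Dud} shows that the matrix of weights contains, modulo $p$, every small matrix of zeros and ones. One such matrix forces a large finite isotropy group, however it is lifted to the integers. For $p=2$ and $r=0$, this last step is a variant of the Fano obstruction in \cite[Section 2]{KWW1}. Theorem~\ref{thm:F} is related to the study of good codes in minor-closed classes \cite{Kas,NvZ}, and packing bounds from Vapnik--Chervonenkis theory were applied to matroids before in \cite{DHKMU}.

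Section~\ref{sec:prelim} collects the results we quote. Theorems~\ref{thm:E} and~\ref{thm:F} are proved in Sections~\ref{sec:E} and~\ref{sec:F}, which involve no geometry. Section~\ref{sec:A} contains the proof of Theorem~\ref{thm:A}, and Section~\ref{sec:C} those of Theorem~\ref{thm:C} and Corollary~\ref{cor:D}. In Section~\ref{sec:B} we study torus actions on $\s^2\times\HP^m$ and prove Theorem~\ref{thm:B}.

\section{Preliminaries}\label{sec:prelim}

Cohomology has rational coefficients. Curvature enters through the following theorems of Frankel \cite{Fra} and Wilking \cite[Theorem 2.1 and Lemma 2.2]{Wil}.

\begin{theorem}\label{thm:conn}
Let $M^n$ be closed and positively curved, and let $N_1^{n-k_1}$ and $N_2^{n-k_2}$ be closed, embedded, totally geodesic submanifolds.
\begin{enumerate}
\item[a)] (Frankel) If $k_1+k_2\le n$, then $N_1$ and $N_2$ intersect.
\item[b)] (Connectedness Lemma) The inclusion $N_1\to M$ is $(n-2k_1+1)$-connected. It is $(n-2k_1+2)$-connected if $N_1$ is a fixed-point component of a non-trivial isometric circle action. If $k_1\le k_2$, then $N_1\cap N_2\to N_2$ is $(n-k_1-k_2)$-connected.
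\end{enumerate}
\end{theorem}

\begin{lemma}[Periodicity Lemma]\label{lem:per}
If $P^f\to N^{f+k}$ is an $f$-connected inclusion of closed, orientable manifolds, then there is $e\in H^k(N)$ such that multiplication by $e$ maps $H^i(N)$ onto $H^{i+k}(N)$ for $0\le i<f$.
\end{lemma}

Let a torus $\gT$ act isometrically on a closed, orientable, positively curved manifold. By results of Berger and Sugahara, it has an orbit of dimension at most one, and a fixed point if the dimension is even. Every fixed-point component of a subgroup of $\gT$ is $\gT$-invariant, totally geodesic, orientable, and of even codimension. For these facts see \cite[Theorems 1.7 and 1.8]{KWW1}. We also need the known results on the cohomology of such components.

\begin{theorem}\label{thm:fix}
Let a torus $\gT$ act effectively and isometrically on a closed, orientable, positively curved manifold, and let $F$ be a fixed-point component of a closed subgroup $\mathsf H\subseteq\gT$.
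\begin{enumerate}
\item[a)] \cite[Theorem A and Lemma 1.10]{KWW1} If $\dim\mathsf H\ge5$, then $F$ is standard.
\item[b)] \cite[Theorem A]{Nie} If $\mathsf H$ is a four-torus, then $F$ is standard.
\item[c)] \cite[Theorems B and E]{NW} If $\mathsf H$ is a three-torus, or a two-torus whose weights at $F$ lie on two lines, then $F$ is standard or has the cohomology ring of $\s^2\times\HP^m$.
\end{enumerate}
\end{theorem}

The following recognition theorem has no curvature assumption.

\begin{theorem}[{\cite[Theorem C]{Nie}}]\label{thm:rec}
Let $\gT^d$ with $d\ge5$ act effectively on a closed, orientable manifold $M$ of even dimension with vanishing odd Betti numbers. If all fixed-point components of all subtori of codimension two are standard, then so is $M$.
\end{theorem}

Finally we fix notation for equivariant cohomology. We regard $H^*(B\gT)$ as a ring of polynomials on the Lie algebra of $\gT$, and weights as linear forms. For a class $z\in H_{\gT}^*(X)$ and a fixed point $q$, let $z(q)\in H^*(B\gT)$ be the restriction of $z$ to $q$. If $X$ has vanishing odd Betti numbers, then so do the fixed-point sets of all subtori, and lifts of a basis of $H^*(X)$ form a basis of $H_{\gT}^*(X)$ over $H^*(B\gT)$. The next lemma is well known (cf.\ \cite[Lemma 4.2]{KWW1}).

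\begin{lemma}\label{lem:sep}
Let $\gT$ act on a closed, orientable manifold $X$ with vanishing odd Betti numbers, and let $q\neq s$ be fixed points.
\begin{enumerate}
\item[a)] For a subtorus $\gK$, the points $q$ and $s$ lie in the same component of $X^{\gK}$ if and only if $z(q)-z(s)$ vanishes on the Lie algebra of $\gK$ for all $z\in H^*_{\gT}(X)$.
\item[b)] Suppose that $q$ is an isolated fixed point, and that the $H^*(B\gT)$-algebra $H_{\gT}^*(X)$ is generated by a class $y$ together with classes that agree at $q$ and $s$. Then $y(q)-y(s)$ divides the product of the weights of $T_qX$, and $q$ and $s$ lie in one fixed-point component of a subtorus of codimension one.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $H^*_{\gT}(X)\to H^*_{\gK}(X)$ is onto, so a) follows from the localization theorem. In b), every difference $z(q)-z(s)$ is a multiple of $y(q)-y(s)$. For the equivariant Thom class of $q$, this difference is the product of the weights. Hence some weight divides $y(q)-y(s)$, and we apply a) to the identity component of its kernel.
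\end{proof}

\section{Proof of the splitting theorem in rank two}\label{sec:E}

Let $S$ be the set of non-zero weights of $V$, taken with both signs. For linearly independent $\alpha,\beta\in S$, the group $\gF=\ker\alpha\cap\ker\beta$ is finite. The quotient $\gT^2/\gF$ acts faithfully on $V^{\gF}$, and its non-zero weights there form the set $S\cap(\Z\alpha+\Z\beta)$. So if the second alternative of Theorem~\ref{thm:E} fails, then
\begin{equation}\label{eq:third}
\text{for all independent $\alpha,\beta\in S$ there are $a,b\in\Z\setminus\{0\}$ with $a\alpha+b\beta\in S$.}
\end{equation}

Choose $\alpha,\beta\in S$ with $|\det(\alpha,\beta)|$ maximal, and scale the determinant so that this maximum is one. The integers in \eqref{eq:third} are then $\pm1$. After changing the sign of $\beta$ if necessary, $S$ contains
\[
\rho_1=\alpha,\qquad \rho_2=\beta,\qquad \rho_3=-\alpha-\beta .
\]
The linear functions $x_i=\det(\rho_i,\cdot\,)$ sum to zero, and $|x_i|\le1$ on $S$. Also $x_i(\rho_j)=\pm1$ for $i\ne j$.

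Suppose that some $\gamma\in S$ lies on none of the three lines $x_i=0$. Two of the three numbers $x_i(\gamma)$ have the same sign, say $x_2(\gamma)$ and $x_3(\gamma)$. By \eqref{eq:third} there is a weight $\delta=a\rho_1+b\gamma$ with $a,b\ne0$. In
\[
x_i(\delta)=a\,x_i(\rho_1)+b\,x_i(\gamma),\qquad i=2,3,
\]
the first terms are non-zero integers of opposite signs, while the second terms are non-zero and of equal sign. Hence $|x_i(\delta)|>1$ for one of the two indices, a contradiction.

Thus every element of $S$ has the form $t\rho_i$, say with $i=1$. Apply \eqref{eq:third} to $t\rho_1$ and $\rho_2$. The weight $at\rho_1+b\rho_2$ must lie on the line through $\rho_3$, so $at=b$. The bound $|x_1|\le1$ gives $b=\pm1$. Therefore $\rho_1$ is an integer multiple of $t\rho_1$, and $V$ has Wallach type. \qed

\section{Fixed-point sets of small codimension}\label{sec:F}

We prove Theorem~\ref{thm:F} after two lemmas, one arithmetic and one combinatorial. We write $\Z_p=\Z/p\Z$, and $\Z_{(p)}$ for the ring of rational numbers with denominator prime to $p$.

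\subsection{Lifting a matrix from $\Z_p$}
Let $J$ be the square matrix of size $p+1$ with all entries one. Let $E$ be the $(p+2)\times(p+1)$ matrix obtained by putting a row of ones on top of $J-I$, and let $E_s$ be block diagonal with $s$ blocks equal to $E$. The rows of $E_s$ are non-zero and pairwise distinct.

\begin{lemma}\label{lem:lift}
Every matrix over $\Z_{(p)}$ that is congruent to $E_s$ modulo $p$ has a square submatrix that is invertible over $\Q$ and has corank at least $s$ modulo $p$.
\end{lemma}

\begin{proof}
For $s=1$ we show that some minor is divisible by $p$ but not by $p^2$. Suppose there is no such minor. Multiplying the columns by units, we make the first row consist of ones. The $1\times1$ minors show that entries divisible by $p$ are divisible by $p^2$. The $2\times2$ minors involving the first row show that, within each row, the remaining entries agree modulo $p^2$. After multiplying the rows by units, the last $p+1$ rows are therefore congruent to $J-I$ modulo $p^2$. But $\det(J-I)=\pm p$, a contradiction.

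For $s>1$, choose a square submatrix $G$ of the first block whose determinant is $p$ times a unit, so that $pG^{-1}$ has entries in $\Z_{(p)}$. Discard the other rows and columns of the first block. What remains has the form
\[
\begin{pmatrix}G&B\\ C&D\end{pmatrix},\qquad B\equiv0,\quad C\equiv 0,\quad D\equiv E_{s-1}\pmod p .
\]
The Schur complement $D-CG^{-1}B$ has entries in $\Z_{(p)}$ and is again congruent to $E_{s-1}$. By induction it has a square submatrix $D'$ with $\det D'\ne0$ and corank at least $s-1$ modulo $p$. The rows and columns of $G$ and $D'$ together select a submatrix of the original matrix. Its determinant is $\det G\det D'\neq0$, and modulo $p$ it is block diagonal with blocks $G$ and $D'$.
\end{proof}

\subsection{Families of functions that are far apart}
Let $\mathcal C$ be a set of functions from a finite set $X$ to $\Z_p$. A subset $Y\subseteq X$ is \emph{shattered} if one can choose two values $a_w\ne b_w$ for each $w\in Y$ so that every element of $\prod_{w\in Y}\{a_w,b_w\}$ is the restriction of a function in $\mathcal C$. If $|X|=m$ and no subset of size $v+1$ is shattered, then
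\begin{equation}\label{eq:sauer}
|\mathcal C|\le\sum_{i=0}^v\binom mi\binom p2^{i}.
\end{equation}
This version of Sauer's lemma is due to Haussler and Long \cite{HL}. It follows by induction on $m$: remove a point $w$ from $X$, and note that for each pair $a\ne b$ the restricted functions that extend to $w$ by both $a$ and $b$ shatter no set of size $v$.

\begin{lemma}\label{lem:pack}
Let $v\ge1$. Suppose that $\mathcal C$ consists of $p^{8v}$ functions, any two of which differ on more than a quarter of $X$. Then $\mathcal C$ shatters a set of size $v+1$.
\end{lemma}

\begin{proof}
Pick $m=40(p-1)v$ elements of $X$ independently and uniformly at random. Since $(4/3)^5>4$ and $2^{p-1}\ge p$, two given functions agree on all of them with probability less than
\[
(3/4)^m<2^{-16(p-1)v}\le|\mathcal C|^{-2}.
\]
So there is a set of at most $m$ elements on which the functions are pairwise distinct. If it had no shattered subset of size $v+1$, then \eqref{eq:sauer} and the bound $\sum_{i\le v}\binom mi\le(em/v)^v$ would give
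\[
p^{8v}\le\Bigl(\frac{em}{v}\binom p2\Bigr)^v<\bigl(55\,p(p-1)^2\bigr)^v .
\]
This is false for every $p\ge2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:F}}
Let $\Lambda\cong\Z^d$ be the character lattice of $\gT^d$. Write $V$ as a trivial representation plus a sum of invariant planes, and choose a weight for each plane. The weights generate $\Lambda$, as the representation is faithful. For any set $Y$ of weights, the intersection of their kernels is an isotropy group, and its dual group is $\Lambda/\Z Y$. The hypothesis therefore gives:
\begin{equation}\label{eq:hyp}
\text{if $Y$ spans $\Lambda\otimes\Q$, its span in $\Lambda/p\Lambda$ has codimension at most $r$.}
\end{equation}

The subgroup $\Z_p^d\subseteq\gT^d$ is dual to $\Lambda/p\Lambda$. Let $\gA\cong\Z_p^j$ be a subgroup with annihilator $\gA^\perp\subseteq\Lambda/p\Lambda$, and let $X$ be the list of non-zero weights of $V^{\gA}$, counted with multiplicity. These are the weights that lie in $\gA^\perp$ modulo $p$. If the kernel of the action on $V^{\gA}$ has dimension $h$, then $X$ and $h$ further weights span $\Lambda\otimes\Q$. Their span in $\Lambda/p\Lambda$ has codimension at least $j-h$. So $h\ge j-r$ by \eqref{eq:hyp}, which is the last claim of the theorem.

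Now let $j<d-\ell$. We must find an element of $\Z_p^d\setminus\gA$ whose fixed-point set in $V^{\gA}$ has dimension at least $\frac34\dim V^{\gA}$. If $X$ does not span $\gA^\perp$, some such element fixes all of $V^{\gA}$. Otherwise choose weights $u_1,\dots,u_d$ that form a basis of $\Lambda/p\Lambda$, the first $d-j$ of which span $\gA^\perp$. They form a basis of $\Lambda\otimes\Z_{(p)}$, so every weight can be written as
\[
w=\sum_i c_i(w)u_i,\qquad c_i(w)\in\Z_{(p)} .
\]
Let $\sigma_1,\dots,\sigma_d\in\Z_p^d$ be the dual basis. For $i<i'\le\ell$, the element $\sigma_i\sigma_{i'}^{-1}$ is not in $\gA$, and it fixes the plane with weight $w$ exactly when $c_i(w)\equiv c_{i'}(w)$ modulo $p$. So we are done unless any two of the functions $c_1,\dots,c_\ell$ differ modulo $p$ on more than a quarter of $X$. We assume this and contradict \eqref{eq:hyp}.

Put $v=(p+1)(r+1)$. Lemma~\ref{lem:pack} provides shattered weights $w_0,\dots,w_v$, with values $a_t\ne b_t$ in $\Z_p$. We may assume $a_0\ne0$. Choose an index $i_0$ with $c_{i_0}(w_t)\equiv a_t$ for all $t$. For each row $(\varepsilon_1,\dots,\varepsilon_v)$ of $E_{r+1}$, choose an index $i$ with
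\[
c_i(w_0)\equiv a_0,\qquad c_i(w_t)\equiv a_t+\varepsilon_t(b_t-a_t)\quad\text{for }1\le t\le v .
\]
These indices are distinct from each other and from $i_0$. Since $c_{i_0}(w_0)$ is a unit, replacing $u_{i_0}$ by $w_0$ gives another basis of $\Lambda\otimes\Z_{(p)}$ consisting of weights. For the chosen indices $i$, the new coordinates satisfy
\[
c_i'(w_t)=c_i(w_t)-\frac{c_i(w_0)}{c_{i_0}(w_0)}\,c_{i_0}(w_t)\equiv\varepsilon_t(b_t-a_t).
\]
After multiplying its columns by units, the matrix $(c_i'(w_t))$ is congruent to $E_{r+1}$. Let $I$ and $I'$ be the sets of rows and columns of the submatrix from Lemma~\ref{lem:lift}. In the new basis, replace the $u_i$ with $i\in I$ by the $w_t$ with $t\in I'$. The resulting $d$ weights span $\Lambda\otimes\Q$, but their span in $\Lambda/p\Lambda$ has codimension at least $r+1$. \qed

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

The following consequence of the Connectedness Lemma is of a familiar kind (cf.\ \cite{Wil,KWW2}).

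\begin{lemma}\label{lem:up}
Let $N^{n-k}$ be a closed, orientable, totally geodesic submanifold of a closed, orientable, positively curved manifold $M^n$, with $4k\le n$. If $N$ is standard, then so is $M$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:conn}, $H^i(M)\to H^i(N)$ is an isomorphism for $i\le\frac n2$. If $N$ is a rational sphere, then so is $M$ by Poincar\'e duality. Otherwise $H^*(N)$ is generated by the restriction of a class $x\in H^g(M)$ with $g\in\{2,4\}$. The class $e\in H^k(M)$ dual to $N$ satisfies $e\,x^{(n-k)/g}\ne0$. As $k\le\frac n2$, the class $e$ is a multiple of a power of $x$. Hence $g$ divides $n$ and $x^{n/g}\ne0$. The powers of $x$ span $H^*(M)$ up to degree $\frac n2$, and by Poincar\'e duality in all degrees.
\end{proof}

To prove Theorem~\ref{thm:A}, choose a point $q$ whose orbit has dimension at most one. The identity component $\gT'$ of its isotropy group has rank $d'\ge d-1$ and acts faithfully on $V=T_qM$. The isotropy group of a point near $q$ is contained in that of $q$, so it meets $\gT'$ in a subgroup of finite index. Consequently every finite isotropy group of $\gT'$ on $V$ lies in a finite isotropy group of $\gT^d$ on $M$, and Theorem~\ref{thm:F} applies.

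The assumption on $d$ gives $d'-\ell\ge r+5$. Let $N_j$ be the fixed-point component of $\gA_j$ through $q$. Then
\[
M=N_0\supseteq N_1\supseteq\dots\supseteq N_{r+5},\qquad \dim N_{j+1}\ge\tfrac34\dim N_j ,
\]
and all these manifolds are orientable. The last one is a fixed-point component of the kernel of the action of $\gT'$ on it, which has dimension at least five. So it is standard by Theorem~\ref{thm:fix}~a). Applying Lemma~\ref{lem:up} to each inclusion, we find that $M$ is standard. \qed

\section{Actions of rank two}\label{sec:C}

\subsection{Proof of Theorem~\ref{thm:C}}
If the isotropy representation at $F$ does not have Wallach type, let $\gF$ be the finite group from Theorem~\ref{thm:E}, and let $M'$ be its fixed-point component containing $F$. Then $M'$ is closed, orientable, and positively curved. The two-torus $\gT^2/\gF$ acts effectively on $M'$, and $F$ is a fixed-point component whose weights lie on two lines. Now apply Theorem~\ref{thm:fix}~c). \qed

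\subsection{Positive Euler characteristic}
Roots of small multiplicity are handled by the next lemma. Fixed-point sets of small codimension were used for the same purpose by Rong and Su \cite{RS}, and we include a proof for convenience.

\begin{lemma}\label{lem:cod4}
Let $\gS^1$ act isometrically on a closed, orientable, positively curved manifold $N$ of even dimension. A fixed-point component $F^f$ of codimension $k\in\{2,4\}$ has vanishing odd Betti numbers.
\end{lemma}

\begin{proof}
Let $U$ be the complement of a small open invariant tubular neighborhood of $F$. By the Connectedness Lemma, $H^i(U,\partial U)=H^i(N,F)=0$ for $i\le f-k+2$. Hence $H^i_{\gS^1}(U)\to H^i_{\gS^1}(\partial U)$ is onto for $i\le f-k+1$, and Lefschetz duality gives $H^i(U)=0$ for $i\ge2k-2$.

Let $t$ generate $H^2(B\gS^1)$. By the Gysin sequence, multiplication by $t$ is injective on $H^i_{\gS^1}(U)$ for $i\ge2k-3$. By Frankel's theorem, the fixed-point components in $U$ have dimension less than $k$, so they are points or two-spheres. Localization now shows that $H^i_{\gS^1}(U)=0$ for all odd $i\ge2k-3$.

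The group $H^*_{\gS^1}(\partial U)$ is a free $H^*(F)$-module with basis $1,\dots,t^{k/2-1}$. Let $z\in H^j(F)$ with $j$ odd and $3\le j\le f-3$. Its image in $H^j_{\gS^1}(\partial U)$ extends to $U$. So does $t^{k/2-1}z$, which has odd degree at least $2k-3$ and therefore vanishes. Hence $z=0$. Finally $b_1(F)=b_{f-1}(F)=0$ by positive curvature.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The action lifts to the orientation cover, so we may assume that $M$ is orientable. The fixed-point set is non-empty and has the same Euler characteristic as $M$. It suffices to show that every component $F$ that is not of the excluded kind has $\chi(F)>0$.

If $\dim F\le4$, this follows from $b_1(F)=0$ and Poincar\'e duality. If the isotropy representation does not have Wallach type, it follows from Theorem~\ref{thm:C}. In the remaining case some root $\rho$ has multiplicity at most two. The only non-zero weights in $\Z\rho$ are $\pm\rho$, so $F$ has codimension two or four in the fixed-point component of $\ker\rho$ that contains it. Lemma~\ref{lem:cod4} applies to the action of $\gT^2/\ker\rho$ on that component.
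\end{proof}

\section{Torus actions on $\s^2\times\HP^m$ and the proof of Theorem~\ref{thm:B}}\label{sec:B}

In this section $M$ and $\gT=\gT^5$ are as in Theorem~\ref{thm:B}. A \emph{face} is a fixed-point component of a subtorus. Each face $X$ has vanishing odd Betti numbers and contains a fixed point of $\gT$. The weights of $X$ at such a point span a subspace $V_X\subseteq H^2(B\gT)$ that does not depend on the point, and we call $\dim V_X$ the \emph{rank} of $X$. Conversely, any set of weights at a fixed point spans $V_X$ for a unique face $X$ through that point. Faces of rank one and two are called \emph{lines} and \emph{planes}.

By Theorem~\ref{thm:fix}, faces of rank at most one are standard. A plane is standard or has the cohomology of $\s^2\times\HP^m$ with $m\ge1$, in which case we call it \emph{exceptional}. In view of Theorem~\ref{thm:rec}, Theorem~\ref{thm:B} follows from

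\begin{proposition}\label{pro:noexc}
There are no exceptional planes.
\end{proposition}

\subsection{The structure of an exceptional plane}
Let $P$ be exceptional, and let $x\in H^2_{\gT}(P)$ and $y\in H^4_{\gT}(P)$ be lifts of generators of $H^*(P)$. Every class in $H^4_{\gT}(P)$ has the form
\begin{equation}\label{eq:deg4}
\lambda y+\mu x+\nu,\qquad \lambda\in\Q,\quad \mu\in H^2(B\gT),\quad \nu\in H^4(B\gT).
\end{equation}
For the class $x^2$ we have $\lambda=0$. Completing the square, we arrange that $x^2\in H^4(B\gT)$. Evaluation at a fixed point then shows that $x^2=\gamma^2$ for some $\gamma\in H^2(B\gT)$. In particular $x(q)=\pm\gamma$ at every fixed point $q\in P$.

\begin{lemma}\label{lem:exc}
With this normalization the following hold.
\begin{enumerate}
\item[a)] $\gamma$ is a non-zero element of $V_P$. Every fixed point in $P$ is isolated and lies on a line $L$ with $V_L=\Q\gamma$, its \emph{$\gamma$-line}. This line is a two-sphere, the image of $x$ in $H^2(L)$ is non-zero, and $x$ takes the values $\gamma$ and $-\gamma$ at its two fixed points.
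\item[b)] Let $q\ne s$ be fixed points in $P$ with $x(q)=x(s)$. Then they lie on a common line in $P$. For $z\in H^4_{\gT}(P)$, the difference $z(q)-z(s)$ is either zero, or a product of two elements of $V_P\setminus\Q\gamma$ that divides the product of the weights of $T_qP$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{a).} Let $\gK$ be a subtorus of codimension at most one on which $\gamma$ vanishes. The classes $y^j$ and $xy^j$ with $0\le j\le m$ form a basis of $H^*_{\gK}(P)$, and $x^2=0$ there. So multiplication by $x$ has kernel equal to its image. By localization, $x$ restricts non-trivially to $H^2_{\gK}(L)$ for every component $L$ of $P^{\gK}$. The restriction has square zero, so it lies in $H^2(L)$. Since $L$ is standard, it is a two-sphere.

If $\gamma$ were zero, this would apply both to a component of $P^{\gT}$ and to a line containing it, which is absurd. So $\gamma\ne0$, and we let $\gK$ be the identity component of its kernel. If $\gT$ acted trivially on a component $L$ of $P^{\gK}$, then $x$ would restrict to $x_0\pm\gamma$ with $0\ne x_0\in H^2(L)$, whose square is not $\gamma^2$. Hence $L$ is a line with two isolated fixed points. The values of $x$ at these points differ because $\int_Lx\ne0$.

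\emph{b).} By Lemma~\ref{lem:sep}~b), the two points lie on a line, and $y(q)-y(s)$ divides the product of the weights of $T_qP$. By a) they lie in different components of $P^{\gK}$. Thus $\gamma$ does not divide $y(q)-y(s)$, by Lemma~\ref{lem:sep}~a). By \eqref{eq:deg4}, $z(q)-z(s)$ is a rational multiple of $y(q)-y(s)$.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:noexc}}
Suppose that $P$ is exceptional of dimension $f\ge6$, and keep the notation above. We begin as in \cite{NW}. A three-torus fixes $P$, and by the Sylvester--Gallai theorem some two-dimensional space of linear forms contains exactly two of the lines spanned by its weights at $P$. This gives a face $M'$ of rank four and faces $N,N'\subseteq M'$ of rank three that meet transversely along $P$. Assume $\dim N\le\dim N'$. By the Connectedness Lemma, $N\cap N'=P$, and the inclusion $P\to N$ is $f$-connected.

Hence $H^i_{\gT}(N)\to H^i_{\gT}(P)$ is an isomorphism for $i<f$. We extend $x$ and $y$ to $N$. The relation $x^2=\gamma^2$ and the description \eqref{eq:deg4} remain valid on $N$. From now on all lines and planes are taken in $N$. We call a fixed point $s\in N$ \emph{positive} if $x(s)=\gamma$, and two fixed points \emph{adjacent} if they lie on a common line.

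Suppose that a plane contains a line on which $x$ is non-zero in ordinary cohomology. This plane has dimension at least four and carries a non-zero class of degree two with square zero. So it is exceptional, and Lemma~\ref{lem:exc} applies to it with the same $x$ and $\gamma$. We use this repeatedly. The first claim is the Pontryagin class argument of Nienhaus and Wulle.

\medskip\noindent
{\bf Claim 1.} If $q\in P$ and $s\in N$ are distinct positive fixed points, then $y(q)\ne y(s)$.

\medskip
For $s\in P$ this follows from Lemma~\ref{lem:sep}~b). Let $s\notin P$, and let $\gC$ be the two-torus that fixes $N'$. Let $z$ be the equivariant first Pontryagin class of the normal bundle of $N$ in $M'$. Its value at a fixed point is the sum of the squares of the normal weights. So $z(q)$ vanishes on the Lie algebra of $\gC$. If $z(s)$ did as well, $\gC$ would act trivially on the normal space at $s$. The fixed-point component of $\gC$ in $M'$ through $s$ would then have dimension at least $\dim M'-\dim N\ge\dim M'-\dim N'$. By Frankel's theorem it would meet $N'$ and hence equal $N'$, contradicting $N\cap N'=P$. Thus $z(q)\ne z(s)$, and the claim follows from \eqref{eq:deg4}.

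\medskip\noindent
{\bf Claim 2.} Let $q\in P$ be positive, and let $Q\ne Q'$ be planes containing its $\gamma$-line. If $s\in Q$ and $s'\in Q'$ are positive and different from $q$, then $s$ and $s'$ are neither equal nor adjacent.

\medskip
Write $V_Q=\langle\gamma,\sigma\rangle$ and $V_{Q'}=\langle\gamma,\sigma'\rangle$. By Claim~1 and Lemma~\ref{lem:exc}~b), applied to $Q$ and $Q'$,
\[
y(s)-y(s')\equiv b\sigma^2-b'\sigma'^2\pmod\gamma\qquad\text{with }b,b'\in\Q\setminus\{0\}.
\]
As $\gamma,\sigma,\sigma'$ are linearly independent, this quadratic form has rank two modulo $\gamma$. In particular $s\neq s'$. Suppose a line $L$ with $V_L=\Q\tau$ contains both points. It is not the $\gamma$-line of $s$, which has only one positive point. So these two lines span a plane, and by Lemma~\ref{lem:exc}~b) for this plane, $y(s)-y(s')$ is a multiple of $\tau^2$ modulo $\gamma$. This is a contradiction.

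\medskip\noindent
{\bf Claim 3.} If $q\in P$ is positive, then exactly one plane $Q_q\ne P$ contains its $\gamma$-line.

\medskip
There is at least one, since $N$ has rank three. Suppose that three planes, counting $P$, contain the $\gamma$-line. Choose in each of them another line through $q$. Two of these lines, say $L\subseteq Q$ and $L'\subseteq Q'$, are either both two-dimensional or both of larger dimension. Choose fixed points $s\in L$ and $s'\in L'$ other than $q$. They are positive, because $x(s)-x(q)\in V_L$ and $x(s')-x(q)\in V_{L'}$, while $\gamma$ lies in neither space.

Let $R$ be the plane spanned by $L$ and $L'$. By Claim~2 and Lemma~\ref{lem:sep}~b), it is not standard. So it is exceptional, with its own normalized class $x_R$ and weight $\gamma_R$. By Claim~2 and Lemma~\ref{lem:exc}~b), $x_R(s)\ne x_R(s')$. Since $x_R$ takes only two values, we may assume $x_R(s)=x_R(q)\ne x_R(s')$. Then $L'$ is the $\gamma_R$-line of $q$. It is two-dimensional, and hence so is $L$.

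Now apply Lemma~\ref{lem:exc}~b) to $y(q)-y(s)\ne0$ in both $Q$ and $R$. The two linear factors lie in $V_Q\cap V_R=V_L$, and their product divides the product of the weights of $T_qQ$. So at least two weights at $q$, counted with multiplicity, lie in $V_L$. This gives $\dim L\ge4$, a contradiction.

\medskip\noindent
{\bf Claim 4.} The codimension $k$ of $P$ in $N$ is less than $f$.

\medskip
Every weight of $T_qN$ lies in a plane through the $\gamma$-line of $q$, so Claim~3 gives $\dim Q_q=k+2$. Since $\chi(P)\ge4$, there are distinct positive points $q,q'\in P$. If $k\ge f$, then $Q_q$ and $Q_{q'}$ intersect, by Frankel's theorem in $N^{f+k}$. The intersection is a union of faces, so it contains a fixed point. It also contains the $\gamma$-line of that point, and hence a positive point $s$. We may assume $s\ne q$. By Claim~2 for the planes $P$ and $Q_q$, the points $q'$ and $s$ are neither equal nor adjacent. But both are positive points of $Q_{q'}$, which contradicts Lemma~\ref{lem:exc}~b).

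\medskip
By the Periodicity Lemma and Poincar\'e duality, $H^*(N)$ is generated in degrees at most $k$. By Claim~4, it is therefore generated by $x$ and $y$. Lemma~\ref{lem:sep}~b) now shows that a positive point of $P$ is adjacent to every other positive point of $N$. Taking positive points $q'\in P$ and $s\in Q_q$ different from $q$, we contradict Claim~2. This proves Proposition~\ref{pro:noexc} and Theorem~\ref{thm:B}. \qed

\begin{thebibliography}{DHKMU}

\bibitem[DHKMU]{DHKMU} J.~Davies, M.~Hatzel, K.~Knauer, R.~McCarty, and T.~Ueckerdt, \emph{Girth in $GF(q)$-representable matroids}, preprint, 2025.

\bibitem[Dud]{Dud} R.~M.~Dudley, \emph{Central limit theorems for empirical measures}, Ann. Probab. \textbf{6} (1978), 899--929.

\bibitem[Fra]{Fra} T.~Frankel, \emph{Manifolds with positive curvature}, Pacific J. Math. \textbf{11} (1961), 165--174.

\bibitem[GFL]{GFL} S.~Guo, E.~X.~Fang, and J.~Lu, \emph{A metric with positive sectional curvature on $S^3\times S^3$}, arXiv:2609.11980.

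\bibitem[HL]{HL} D.~Haussler and P.~M.~Long, \emph{A generalization of Sauer's lemma}, J. Combin. Theory Ser. A \textbf{71} (1995), 219--240.

\bibitem[Kas]{Kas} N.~Kashyap, \emph{A decomposition theory for binary linear codes}, IEEE Trans. Inform. Theory \textbf{54} (2008), 3035--3058.

\bibitem[KWW1]{KWW1} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Splitting of torus representations and applications in the Grove symmetry program}, arXiv:2106.14723.

\bibitem[KWW2]{KWW2} L.~Kennard, M.~Wiemeler, and B.~Wilking, \emph{Positive curvature, torus symmetry, and matroids}, arXiv:2212.08152.

\bibitem[NvZ]{NvZ} P.~Nelson and S.~H.~M.~van Zwam, \emph{On the existence of asymptotically good linear codes in minor-closed classes}, IEEE Trans. Inform. Theory \textbf{61} (2015), 1153--1158.

\bibitem[Nie]{Nie} J.~Nienhaus, \emph{An improved four-periodicity theorem and a conjecture of Hopf with symmetry}, arXiv:2211.13151.

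\bibitem[NW]{NW} J.~Nienhaus and D.~Wulle, \emph{The Hopf conjecture with $T^3$-symmetry}, arXiv:2610.22173.

\bibitem[RS]{RS} X.~Rong and X.~Su, \emph{The Hopf conjecture for manifolds with abelian group actions}, Commun. Contemp. Math. \textbf{7} (2005), 121--136.

\bibitem[Wal]{Wal} N.~R.~Wallach, \emph{Compact homogeneous Riemannian manifolds with strictly positive sectional curvature}, Ann. of Math. (2) \textbf{96} (1972), 277--295.

\bibitem[Wil]{Wil} B.~Wilking, \emph{Torus actions on manifolds of positive sectional curvature}, Acta Math. \textbf{191} (2003), 259--297.

\end{thebibliography}

\end{document}
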